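# Induced Ramsey numbers of bounded-degree graphs: an exponent independent of the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $d$ such that every $n$-vertex graph $H$ of maximum degree $\Delta$ has induced Ramsey number at most $C(\Delta)n^d$. This answers a question of Conlon, Fox and Sudakov. The best previous bound was $n^{\Delta+2+o(1)}$, and any host graph that does not depend on $H$ needs $\Omega(n^{\Delta/2})$ vertices. Our host is defined by inner products over a finite field, with a connection set that encodes $H$.

## 1. Introduction

The *induced Ramsey number* $r_{\rm ind}(H)$ is the least order of a graph $\Gamma$ such that every red/blue colouring of $E(\Gamma)$ contains a monochromatic copy of $H$ that is induced in $\Gamma$.

Let $H$ have $n$ vertices and maximum degree at most a fixed $\Delta$. Its ordinary Ramsey number is linear in $n$ [6]. Trotter conjectured that $r_{\rm ind}(H)$ is polynomial in $n$, and Łuczak and Rödl [15] proved this. Their bound was improved to

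- $n^{O(\Delta\log\Delta)}$ by Fox and Sudakov [10],
- $O(n^{2\Delta+8})$ by Conlon, Fox and Zhao [8],
- $n^{\Delta+2}(\log n)^{O(1)}$ by Carenini [4].

The last two bounds hold for any fixed number of colours. Linear bounds are known for cycles [13], bounded-degree trees [11], and graphs of bounded degree and bounded treewidth [14]. Without any degree restriction, $r_{\rm ind}(H)\le 2^{O(n)}$ [2].

The hosts in [4, 8, 10] depend only on $n$ and $\Delta$, so they contain every $n$-vertex graph of maximum degree $\Delta$ as an induced subgraph. By counting, such a host has $\Omega(n^{\Delta/2})$ vertices (see [3, 8]). Conlon, Fox and Sudakov [7, Section 3.1] asked whether the exponent in the bound for $r_{\rm ind}(H)$ can nevertheless be made independent of $\Delta$. We show that it can.

**Theorem 1.** *For every $\Delta$ there is a constant $C(\Delta)$ such that every $n$-vertex graph $H$ of maximum degree at most $\Delta$ satisfies*
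$$r_{\rm ind}(H)\le C(\Delta)\,n^{5400}.$$

We have not optimised the exponent. The proof is self-contained.

### Outline

Take a red and a blue copy of $H$, and orient both acyclically. A *seed* is a pair consisting of one vertex from each copy. The host is a union of $n^2$ sparse pseudorandom relations, one for each seed, on a common vertex set.

Given a colouring, Section 3 selects a colour. For each vertex $u$ in the copy of that colour, it also selects a seed $s_u\ni u$ and a set $Y_u$ of host vertices. For every arc $u\to v$, the chosen colour contains a weighted regular pair between $Y_u$ and $Y_v$ inside the relation of $s_u$.

These pairs are far too sparse for a direct greedy embedding. Section 4 therefore constructs a family of almost induced blow-ups of $H$ inside the host. A random 4-cycle lying over the arc $u\to v$ in a random blow-up is distributed almost like a random 4-cycle in the whole relation of $s_u$. For this to hold, the 4-cycle must not reveal which neighbour of $u$ the vertex $v$ is, or which seed $v$ uses. We mask the first with a random line and the second with a field automorphism. Regularity then passes to a single blow-up, where the pairs are dense, and Section 5 embeds $H$ greedily.

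The dichotomy in Section 3 is in the spirit of Graham, Rödl and Ruciński [12]. The use of 4-cycles to transfer sparse regularity follows Conlon, Fox and Zhao [8]. The masking is inspired by private simultaneous messages [9], private information retrieval [5], and constant-rate conditional disclosure of secrets [1].

### Conventions

Fix $\Delta\ge2$. Adding isolated vertices cannot decrease $r_{\rm ind}$, so we may assume that $n$ is large. Asymptotic notation refers to $n\to\infty$ with $\Delta$ fixed, and is uniform in all other data. Put
$$\beta=\frac1{200\Delta^2},\quad \eta=\frac{\beta^2}{16\Delta^2},\quad \theta=\frac{(\eta/2)^\Delta}{\Delta+1},\quad \rho=\frac{\eta\theta^2}2,\quad \delta=\frac{\rho^2}6,\quad \varepsilon=\frac{\eta^2\delta^3}3,$$
and fix a prime $p\ge200/\rho^4$. All of these depend only on $\Delta$.

Finite sets carry the uniform probability measure unless stated otherwise, and $L^2$ norms are normalised accordingly. Let $\varphi$ be a real function on a product $S\times T$ of finite probability spaces. The maximum of $|\mathbb E\,\varphi(x,y)\alpha(x)\alpha'(y)|$ over $L^2$ unit vectors $\alpha,\alpha'$ is denoted $\|\varphi\|_{\rm op}$. Its maximum over $[-1,1]$-valued $\alpha,\alpha'$ is denoted $\|\varphi\|_{\rm cut}$. Put
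$$C_4(\varphi)=\mathbb E\,\varphi(x,y)\varphi(x,y')\varphi(x',y)\varphi(x',y').$$
This is the sum of the fourth powers of the singular values of $\varphi$, so $\|\varphi\|_{\rm cut}^4\le\|\varphi\|_{\rm op}^4\le C_4(\varphi)$.

## 2. The host graph

### Seeds and automorphisms

Let $H_{\rm red}$ and $H_{\rm blue}$ be disjoint copies of $H$, and let $V$ be the union of their vertex sets. Choose a proper vertex colouring $\kappa:V\to[2\Delta+2]$ that uses the first $\Delta+1$ values on $H_{\rm red}$ and the others on $H_{\rm blue}$. Call $\kappa(v)$ the *type* of $v$. Orient each edge towards its endpoint of larger type, and write $N^+$ and $N^-$ for out- and in-neighbourhoods.

A *seed* is a pair $s=\{u,u'\}$ with $u\in V(H_{\rm red})$ and $u'\in V(H_{\rm blue})$. Put $N^+(s)=N^+(u)\cup N^+(u')$.

Let $\ell_1,\dots,\ell_{2\Delta+2}$ be the first $2\Delta+2$ primes, and let $K$ be the field of order $p^{\ell_1\cdots\ell_{2\Delta+2}}$. Thus $|K|=O(1)$. Choose an extension field $\mathbb F$ of $K$ whose order $q$ satisfies
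$$n^9\le q\le |K|n^9.$$

For $v\in V$, let $\Lambda_v\subseteq K$ be the set of elements of degree exactly $\ell_{\kappa(v)}$ over $\mathbb F_p$. Then $|\Lambda_v|=p^{\ell_{\kappa(v)}}-p\ge p$. For each seed $s$, define an automorphism of $\mathbb F$ by
$$\sigma_s(t)=t^{p^{e_s}},\qquad e_s=\prod_{i\in\kappa(N^+(s))}\ell_i.$$
An element of $\Lambda_v$ is fixed by $\sigma_s$ exactly when $\kappa(v)\in\kappa(N^+(s))$. Hence, for $u\in s$,
$$\begin{aligned}&\sigma_s\text{ fixes every element of }\Lambda_v&&\text{if }v\in N^+(u),\\ &\sigma_s\text{ fixes no element of }\Lambda_v&&\text{if }v\in N^-(u)\cup\{u\}.\end{aligned}\tag{1}$$

### The connection set

We choose elements $\gamma_v\in\mathbb F$ for $v\in V$ and $z_s\in\mathbb F$ for seeds $s$. Put
$$W_s=\operatorname{span}_K\{\gamma_v:v\in N^+(s)\},\qquad Z_s=z_s+W_s,$$
so that $|Z_s|=O(1)$. We require that
$$(Z_s+\gamma_v)\cap Z_{s'}=\varnothing\quad\text{for all seeds }s,s'\text{ and all }v\in V\setminus N^+(s).\tag{2}$$

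Such a choice exists. Condition (2) forbids $O(n^5)$ linear equations in the $\gamma$'s and $z$'s. Each equation is nontrivial: $z_s$ has coefficient $1$ if $s\ne s'$, and $\gamma_v$ has coefficient $1$ if $s=s'$. A uniformly random choice therefore fails with probability $O(n^5/q)<1$.

Define subsets of $\mathbb F^2$ by
$$L_s=\{(t,\sigma_s(t)+z):t\in\mathbb F,\ z\in Z_s\},\qquad L=\bigcup_sL_s.$$
Then $|L_s|=q|Z_s|$ and $|L|=O(n^2q)$.

### The graph

Let $X_k=\mathbb F^{2\times k}\times\mathbb F^k$. For $x=(A_x,b_x)$ and $y=(A_y,b_y)$ in $X_k$, define the *bracket*
$$[x,y]=A_xb_y\in\mathbb F^2.$$
The host $\Gamma$ has vertex set $X=X_{200}$. Distinct vertices $x,y$ are adjacent if $[x,y]\in L$ or $[y,x]\in L$. Thus
$$|V(\Gamma)|=q^{600}=O(n^{5400}).$$
We shall show that every red/blue colouring of $E(\Gamma)$ contains a monochromatic induced copy of $H$.

For each seed, put
$$\nu_s(x,y)=\frac{q^2}{|L_s|}\,\mathbf 1\{[x,y]\in L_s\},$$
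so that $0\le\nu_s\le q$.

**Lemma 2.** *Let $\mathbf a=(a_1,\dots,a_k)$ and $\mathbf b=(b_1,\dots,b_l)$ range over tuples of vectors in $\mathbb F^{200}$. Given $I\subseteq[k]\times[l]$ and elements $m_{ij}\in\mathbb F$, put*
$$\psi(\mathbf a,\mathbf b)=q^{|I|}\,\mathbf 1\{a_i\cdot b_j=m_{ij}\text{ for all }(i,j)\in I\}.$$
*Then $\|\psi-1\|_{\rm op}\le q^{|I|-100}$.*

*Proof.* For a nontrivial additive character $\chi$ of $\mathbb F$,
$$\psi-1=\sum_{0\ne\lambda\in\mathbb F^I}\chi\Big(\sum_{(i,j)\in I}\lambda_{ij}(a_i\cdot b_j-m_{ij})\Big).$$
Each summand is a constant of modulus one times $\chi(B(\mathbf a,\mathbf b))$, where $B$ is a bilinear form of rank $r\ge200$. By Parseval's identity, its operator norm is $q^{-r/2}$. ∎

Write $\mu(S)=|S|/|X|$, and call $S\subseteq X$ *large* if $\mu(S)\ge n^{-2}$. The function $\nu_s$ is an average of kernels from Lemma 2 with $|I|=2$. Restricting to $S\times T$ multiplies the operator norm by at most $(\mu(S)\mu(T))^{-1/2}$. Therefore
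$$\big\|(\nu_s-1)|_{S\times T}\big\|_{\rm op}\le q^{-97}\qquad\text{for all large }S,T.\tag{3}$$

## 3. Regular pairs in one colour

Fix a red/blue colouring of $E(\Gamma)$, and extend it arbitrarily to a symmetric colouring of $X\times X$. Once a colour is specified, let $f_s$ be $\nu_s$ times the indicator of that colour, and put
$$d_s(S,T)=\mathbb E_{x\in S,\,y\in T}\,f_s(x,y).$$
We write $d_s(x,T)$ and $d_s(S,y)$ when one set is a singleton, and add a superscript when the colour needs to be named. Put $\tau=n^{-3/2}$.

Call $T$ *$(S,s)$-homogeneous* if every nonempty $T'\subseteq T$ satisfies
$$\frac{|T'|}{|T|}\,\big\|d_s(\cdot,T')-d_s(\cdot,T)\big\|_{L^2(S)}\le\varepsilon.$$

**Lemma 3.** *There is $c_0=c_0(\Delta)\in(0,1)$ with the following property. Fix a colour and at most $\Delta$ pairs $(S_i,s_i)$, each consisting of a large set and a seed. Then every $R\subseteq X$ with $\mu(R)\ge\tau/2$ has a subset of size at least $c_0|R|$ that is $(S_i,s_i)$-homogeneous for all $i$.*

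*Proof.* Put $F(T)=(d_{s_i}(\cdot,T))_i\in\bigoplus_iL^2(S_i)$. Suppose that $T$ is large and $T'\subseteq T$ has relative size $t>0$. Since $0\le f_s\le\nu_s$, (3) gives
$$t\|F(T')\|\le\sqrt\Delta\,(t+q^{-97}).\tag{4}$$
In particular, $\|F(T)\|^2\le2\Delta$.

Suppose that $T$ fails one of the homogeneity conditions. Then it has a partition $T'\cup T''$, with relative sizes $t$ and $1-t$, such that
$$t\|F(T')-F(T)\|=(1-t)\|F(T'')-F(T)\|>\varepsilon.$$
The equality holds because $F(T)=tF(T')+(1-t)F(T'')$. By (4), both $t$ and $1-t$ are at least $\varepsilon/(3\Delta)$. Moreover,
$$t\|F(T')\|^2+(1-t)\|F(T'')\|^2\ge\|F(T)\|^2+t\|F(T')-F(T)\|^2\ge\|F(T)\|^2+\varepsilon^2.$$
So passing to one of the two parts increases $\|F\|^2$ by at least $\varepsilon^2$.

Start with $T=R$ and repeat. The sets remain large for any bounded number of steps, so the process stops within $2\Delta/\varepsilon^2$ steps. Take $c_0=(\varepsilon/(3\Delta))^{2\Delta/\varepsilon^2}$. ∎

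The next proposition is the only place where we use that there are just two colours.

**Proposition 4.** *There is a colour, with corresponding copy $H'\in\{H_{\rm red},H_{\rm blue}\}$, for which the following holds. One can assign to each $u\in V(H')$ a seed $s_u\ni u$ and a set $P_u\subseteq X$ with $\mu(P_u)\ge c_0\tau/2$, so that in this colour:*

*(a) $P_v$ is $(P_u,s_u)$-homogeneous for every arc $u\to v$;*

*(b) for every $u$, the set*
$$Y_u=\{x\in P_u:d_{s_u}(x,P_v)\ge\eta\text{ for all }v\in N^+(u)\}$$
*has size at least $\eta|P_u|$.*

*Proof.* **Case 1.** *There are $u_0\in V(H_{\rm red})$ and $U\subseteq X$ with $\mu(U)\ge\tau$ such that $d^{\rm red}_s(U,U)\le\beta$ for every seed $s\ni u_0$.*

Choose blue, and put $s_v=\{u_0,v\}$ for $v\in V(H_{\rm blue})$. We choose the sets $P_v$ in increasing order of type. Let $R_v$ consist of those $y\in U$ for which
$$d^{\rm red}_{s_v}(y,U)\le4\beta\qquad\text{and}\qquad d^{\rm red}_{s_u}(P_u,y)\le16\Delta\beta\ \text{ for all }u\in N^-(v).$$
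Inductively $P_u\subseteq R_u$, so $d^{\rm red}_{s_u}(P_u,U)\le4\beta$. By Markov's inequality, the first condition excludes at most a quarter of $U$. The remaining conditions together exclude at most another quarter. Hence $|R_v|\ge|U|/2$, and Lemma 3 gives $P_v\subseteq R_v$ of the required size satisfying (a) in blue.

For an arc $u\to v$, we have $d^{\rm red}_{s_u}(P_u,P_v)\le16\Delta\beta$. Thus $d^{\rm red}_{s_u}(x,P_v)\le1/4$ for all but a $64\Delta\beta$ proportion of $x\in P_u$. By (3), we also have $d^{\rm red}_{s_u}(x,P_v)+d^{\rm blue}_{s_u}(x,P_v)\ge3/4$ for all but an $o(1)$ proportion. Therefore
$$|Y_u|/|P_u|\ge1-64\Delta^2\beta-o(1)\ge\eta.$$

**Case 2.** *For every $v\in V(H_{\rm red})$ and every $U$ with $\mu(U)\ge\tau$, some seed $s\ni v$ has $d^{\rm red}_s(U,U)>\beta$.*

Choose red. We first prepare short lists of possible choices at each vertex. A single point of $X$ will then select consistently from all the lists.

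An *input at $v$* is a family $(P_u,s_u)_{u\in N^-(v)}$ with $\mu(P_u)\ge\tau$ and $s_u\ni u$. An *option* for this input is a pair $(P,s)$ such that $\mu(P)\ge\tau$, $s\ni v$, and $P$ is $(P_u,s_u)$-homogeneous for every $u\in N^-(v)$. A point $y\in X$ *accepts* the option if
$$d_s(P,y)\ge\beta/2\tag{5}$$
and
$$\mathbb E_{x\in P_u}\,f_{s_u}(x,y)\,\mathbf 1\{d_{s_u}(x,P)<\eta\}\le\frac\beta{4\Delta}\qquad\text{for all }u\in N^-(v).\tag{6}$$

*Claim. Every input has a list of $O(\log n)$ options such that all but an $O(\tau)$ proportion of the points of $X$ accept some option on the list.*

Build the list one option at a time, and let $R$ be the set of points accepting no option listed so far. Suppose that $\mu(R)\ge\tau/c_0$. Lemma 3 and the case hypothesis give an option $(P,s)$ with $P\subseteq R$, $|P|\ge c_0|R|$ and $d_s(P,P)>\beta$. If $Q\subseteq P$ is the set of points satisfying (5), then (3) gives
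$$\beta<d_s(P,P)\le\beta/2+|Q|/|P|+o(1).$$
For each $u$, the left side of (6) has average at most $\eta$ over $y\in P$. So (6) fails on at most a $4\Delta^2\eta/\beta=\beta/4$ proportion of $P$. It follows that at least $\beta|P|/5\ge c_0\beta|R|/5$ points of $R$ accept $(P,s)$. After $O(\log n)$ steps we have $\mu(R)<\tau/c_0$, which proves the claim.

In increasing order of type, define $\mathcal D_v$ to be the union of these lists over all inputs in $\prod_{u\in N^-(v)}\mathcal D_u$. If $N^-(v)$ is empty, there is a single empty input. There are at most $\Delta+1$ types, and in-degrees are at most $\Delta$. Hence $|\mathcal D_v|\le(\log n)^{O(1)}$, and there are at most $n(\log n)^{O(1)}$ lists in total.

There is a point $y^*\in X$ with the following two properties.

- It accepts an option on every one of these lists.
- For every $u$ and every choice of $(P_w,s_w)\in\mathcal D_w$ for $w\in\{u\}\cup N^+(u)$, the resulting set $Y_u$ satisfies
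$$\mathbb E_{x\in P_u}\,\mathbf 1_{Y_u}(x)\,\nu_{s_u}(x,y^*)\le|Y_u|/|P_u|+\beta/8.\tag{7}$$

Indeed, a uniformly random point fails the first property with probability at most $\tau n(\log n)^{O(1)}=o(1)$. There are at most $n(\log n)^{O(1)}$ instances of (7). By (3) and Chebyshev's inequality, each fails with probability $O(q^{-194})$.

Now, in increasing order of type, let $(P_v,s_v)$ be an option accepted by $y^*$ on the list for the input already chosen. Property (a) holds by the definition of an option. Apply (5) at $u$ and (6) at each $v\in N^+(u)$ to get
$$\mathbb E_{x\in P_u}\,\mathbf 1_{Y_u}(x)\,f_{s_u}(x,y^*)\ge\frac\beta2-\Delta\cdot\frac\beta{4\Delta}=\frac\beta4.$$
Together with (7), this gives $|Y_u|/|P_u|\ge\beta/8\ge\eta$. ∎

From now on, fix the colour, the copy $H'$ and the data $s_u,P_u,Y_u$ given by Proposition 4. Every $Y_u$ is large.

**Lemma 5.** *For each arc $u\to v$ of $H'$ there is a function $h_{uv}:Y_u\times Y_v\to[-\eta,1-\eta]$, equal to $-\eta$ on all pairs not of the chosen colour, such that on $Y_u\times Y_v$*
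$$C_4(\nu_{s_u}h_{uv})\le\rho^4/4+o(1).$$

*Proof.* Write $\nu=\nu_{s_u}$, $f=f_{s_u}$ and $d(x)=d_{s_u}(x,P_v)$. Then $d(x)\ge\eta$ on $Y_u$. Set
$$h_{uv}(x,y)=\frac{\eta}{d(x)}\,\mathbf 1\{(x,y)\text{ has the chosen colour}\}-\eta,$$
and put
$$\varphi=\nu h_{uv}=\frac\eta{d(x)}\big(f-d(x)\big)-\eta(\nu-1).$$
Note that $|\varphi|\le\nu$. All norms and averages below are on $Y_u\times Y_v$.

*The cut norm.* The cut norm is attained at $\pm1$-valued functions, each of which is a difference of two indicators. Proposition 4(a), the bounds $|Y_w|\ge\eta|P_w|$, and (3) therefore give
$$\|\varphi\|_{\rm cut}\le2\varepsilon/\eta^2+o(1)\le\delta^3.$$

*The operator norm.* Let $\alpha,\alpha'$ be unit vectors. Write $\alpha=\alpha_0+\alpha_1$, where $\alpha_0=\alpha\mathbf 1\{|\alpha|\le1/\delta\}$. Then $\mathbb E|\alpha_1|\le\delta$. Split $\alpha'$ in the same way. By (3),
$$|\mathbb E\,\varphi\alpha\alpha'|\le|\mathbb E\,\varphi\alpha_0\alpha_0'|+\mathbb E\,\nu|\alpha_1||\alpha'|+\mathbb E\,\nu|\alpha_0||\alpha_1'|\le3\delta+o(1).$$
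Thus $\|\varphi\|_{\rm op}\le3\delta+o(1)$.

*Four-cycles.* Put $\Phi(x,y)=\mathbb E_{x',y'}\,\varphi(x,y')\varphi(x',y')\varphi(x',y)$. By Cauchy–Schwarz,
$$C_4(\varphi)^2=(\mathbb E\,\varphi\Phi)^2\le(\mathbb E\,\nu)(\mathbb E\,\nu\Phi^2).$$
The function $\Phi^2$ is an average of products $\alpha(x)\alpha'(y)$, each bounded in absolute value by $q^6$. So (3) gives $\mathbb E\,\nu\Phi^2=\mathbb E\,\Phi^2+o(1)$, as well as $\mathbb E\,\nu=1+o(1)$. Finally, $\mathbb E\,\Phi^2$ is the sum of the sixth powers of the singular values of $\varphi$, which is at most $\|\varphi\|_{\rm op}^2C_4(\varphi)$. Hence
$$C_4(\varphi)^2\le(9\delta^2+o(1))\,C_4(\varphi)+o(1),$$
and so $C_4(\varphi)\le9\delta^2+o(1)=\rho^4/4+o(1)$. ∎

## 4. Random blow-ups of $H$ in the host

This section does not involve the colouring. We first represent the vertices of $H$ by random elements of $X_9$, and then lift these to $X$.

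### Models

Let $s$ be a seed and let $u\in s$. Choose, independently and uniformly,
$$c\in\Lambda_u,\qquad a_0,\dots,a_7\in\mathbb F,\qquad w_0,w_1\in W_s.$$
The resulting *random model of $(u,s)$* is the element $\xi=(A,b)\in X_9$ given by
$$A=\begin{pmatrix}a_0&a_1&a_2&\cdots&a_7&0\\ \sigma_s(a_0)+z_s+w_0&\sigma_s(a_1)+w_1&\sigma_s(a_2)&\cdots&\sigma_s(a_7)&1\end{pmatrix}$$
and $b=(1,c,c^2,\dots,c^7,\gamma_u)^{\mathsf T}$. We call $c$ the *tag* of $\xi$.

Put $G(t)=\sum_{i=0}^7a_it^i$. The values of $G$ at any eight distinct points are independent and uniform. If $\xi'$ is a model of $(v,r)$ with tag $c'$, then
$$[\xi,\xi']=\Big(G(c'),\ \ \sigma_s\big(G(\sigma_s^{-1}c')\big)+z_s+w_0+c'w_1+\gamma_v\Big).\tag{8}$$

**Lemma 6.** *Let $u,v$ be distinct vertices in the same copy of $H$, and let $s\ni u$ and $r\ni v$ be seeds. Let $\xi_1,\xi_2$ be random models of $(u,s)$ and let $\xi_3,\xi_4$ be random models of $(v,r)$, all independent, with tags $c_1,\dots,c_4$.*

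*(a) Conditional on $c_1$, the bracket $[\xi_1,\xi_1]$ is uniform on $\mathbb F^2$.*

*(b) If $v\notin N^+(u)$, then $\mathbb P([\xi_1,\xi_3]\in L)=O(n^2/q)$.*

*(c) If $u\to v$, then $[\xi_1,\xi_3]\in L_s$ always. Moreover, all but a proportion at most $43/p$ of the quadruples of tags are generic, in the following sense. Conditional on the quadruple, the sixteen brackets $[\xi_i,\xi_j]$ are independent, the four with $i\in\{1,2\}$ and $j\in\{3,4\}$ are uniform on $L_s$, and the other twelve are uniform on $\mathbb F^2$.*

*Proof.* If $\sigma_s$ does not fix $c'$, then the two values of $G$ in (8) are independent and uniform. The bracket is then uniform on $\mathbb F^2$. Together with (1), this proves (a).

For (b), condition on $c_3$ and on the elements $w_0,w_1$ of $\xi_1$. If $\sigma_s$ does not fix $c_3$, the probability is $|L|/q^2=O(n^2/q)$. Otherwise $[\xi_1,\xi_3]=(t,\sigma_s(t)+z)$, where $t$ is uniform and $z\in Z_s+\gamma_v$ is fixed. This point lies in $L_{s'}$ exactly when
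$$t^{p^{e_s}}-t^{p^{e_{s'}}}+z\in Z_{s'}.$$
Since $v\notin N^+(s)$, condition (2) rules this out when $e_s=e_{s'}$. When $e_s\ne e_{s'}$, the left side is a nonconstant polynomial in $t$ of degree at most $|K|$, so there are $O(1)$ solutions. Summing over the $n^2$ seeds $s'$ proves (b).

For (c), note that $\sigma_s$ fixes $c_3$ and $c_4$ by (1), and that $\gamma_v\in W_s$. The first assertion follows from (8). Now consider the two lists
$$c_1,\ c_2,\ c_3,\ c_4,\ \sigma_s^{-1}c_1,\ \sigma_s^{-1}c_2\qquad\text{and}\qquad c_1,\dots,c_4,\ \sigma_r^{-1}c_1,\dots,\sigma_r^{-1}c_4.$$
Within either list, two entries with the same index are distinct by (1). Two entries with different indices coincide with probability at most $1/p$. So with probability at least $1-(15+28)/p$, neither list has a repetition. Condition on such tags.

The four rows of the matrix $([\xi_i,\xi_j])$ now depend on disjoint sets of random choices, so they are independent. By (8) and the distinctness of the second list, the entries in each of rows $3$ and $4$ are independent and uniform on $\mathbb F^2$.

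In each of rows $1$ and $2$, the values of $G$ on the first list are independent and uniform. Also, $w_0+c_3w_1$ and $w_0+c_4w_1$ are independent and uniform on $W_s$, because $c_3,c_4$ are distinct elements of $K$. By (8), the row has independent entries, the first two uniform on $\mathbb F^2$ and the last two uniform on $L_s$. ∎

### Lifts

The group $\mathrm{GL}_{200}(\mathbb F)$ acts on $X$ by $g\cdot(A,b)=(Ag^{-1},gb)$, and this action preserves brackets. Split the $200$ coordinates into blocks of sizes $9$, $100$ and $91$. A *random $g$-lift* of $(A,b)\in X_9$ is
$$g\cdot\left(\begin{pmatrix}A&A'&0\end{pmatrix},\ \begin{pmatrix}b\\0\\b'\end{pmatrix}\right)\in X,$$
where the *padding* $(A',b')\in\mathbb F^{2\times100}\times\mathbb F^{91}$ is uniformly random.

For a tuple $\mathbf x=(x_1,\dots,x_m)$, write $\operatorname{Gram}(\mathbf x)=([x_i,x_j])_{i,j\le m}$. Lifting every entry of a tuple with the same $g$ preserves its Gram matrix.

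**Lemma 7.** *Let $m\le4$, let $\boldsymbol\xi$ be a random element of $X_9^m$ with any distribution, and let $g\in\mathrm{GL}_{200}(\mathbb F)$ be uniform and independent of $\boldsymbol\xi$. Let $\mathbf x$ consist of $g$-lifts of the entries of $\boldsymbol\xi$, with independent paddings. For $\mathbf y\in X^m$ put*
$$\psi(\mathbf y)=q^{2m^2}\,\mathbb P\big(\operatorname{Gram}(\boldsymbol\xi)=\operatorname{Gram}(\mathbf y)\big).$$
*Then every $F:X^m\to[-1,1]$ satisfies*
$$\mathbb E_g\,\Big|\,\mathbb E[F(\mathbf x)\mid g]-\mathbb E_{\mathbf y\in X^m}F(\mathbf y)\psi(\mathbf y)\Big|=O(q^{-2}).$$

*Proof.* Both terms inside the absolute value are linear in the distribution of $\boldsymbol\xi$. By the triangle inequality, we may therefore assume that $\boldsymbol\xi$ is fixed.

Let $\phi$ be the density of the law of $\mathbf x$ with respect to the uniform measure on $X^m$. We first prove that, for all $m\le8$,
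$$\mathbb E_{\mathbf y\in X^m}|\phi(\mathbf y)-\psi(\mathbf y)|=O(q^{-56}).\tag{9}$$

Identify a tuple in $X^m$ with a pair of matrices $\mathbf A\in\mathbb F^{2m\times200}$ and $\mathbf B\in\mathbb F^{200\times m}$, so that its Gram matrix is $\mathbf A\mathbf B$. Call the tuple *nondegenerate* if $\mathbf A$ and $\mathbf B$ both have full rank. Let $M=\operatorname{Gram}(\boldsymbol\xi)$.

The nondegenerate tuples with Gram matrix $M$ form a single orbit. To see this, take two of them. After applying group elements, we may assume that both have $\mathbf A=(I\ \ 0)$. Their second matrices are then $\binom{M}{B_1}$ and $\binom{M}{B_2}$, where $B_1$ and $B_2$ are injective on $\ker M$. Choose an invertible $N$ with $NB_1=B_2$ on $\ker M$. Then $B_2-NB_1=JM$ for some matrix $J$. The element $\left(\begin{smallmatrix}I&0\\J&N\end{smallmatrix}\right)$ maps the first tuple to the second.

Both $\phi$ and $\psi$ are invariant under the group and supported on tuples with Gram matrix $M$. In particular, both are constant on this orbit. To prove (9), it suffices to show that each has mass $O(q^{-56})$ on degenerate tuples and total mass $1+O(q^{-56})$.

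We use the fact that $k$ independent uniform vectors in $\mathbb F^l$ are linearly dependent with probability at most $q^{k-l}$. Applied to the paddings, this shows that the probability density $\phi$ has degenerate mass at most $q^{16-100}+q^{8-91}$. Since $\psi\le q^{128}$, its degenerate mass is at most $q^{128}\cdot2q^{16-200}=2q^{-56}$. For each full-rank $\mathbf A$, the average of $\psi$ over $\mathbf B$ is exactly $1$. So $\psi$ has total mass $1+O(q^{-56})$, and (9) follows.

Now let $m\le4$, and put $T(g)=\mathbb E[F(\mathbf x)\mid g]$ and $T_0=\mathbb E\,F\psi$. By (9), $\mathbb E\,T=T_0+O(q^{-56})$. Applying (9) to the doubled tuple $(\boldsymbol\xi,\boldsymbol\xi)$ gives
$$\mathbb E\,T^2=\mathbb E_{\mathbf y,\mathbf y'}\,(F\psi)(\mathbf y)\,(F\psi)(\mathbf y')\,\psi^\times(\mathbf y,\mathbf y')+O(q^{-56}).$$
Here $\psi^\times$ is the normalised indicator of the prescribed brackets between $\mathbf y$ and $\mathbf y'$, in both directions. It is a kernel as in Lemma 2, with $|I|=4m^2\le64$, so $\|\psi^\times-1\|_{\rm op}\le q^{-36}$. Also,
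$$\|F\psi\|_2^2\le q^{32}\,\mathbb E\,\psi\le2q^{32}.$$
Hence $\mathbb E\,T^2=T_0^2+O(q^{-4})$, and so $\mathbb E(T-T_0)^2=O(q^{-4})$. The lemma follows by Cauchy–Schwarz. ∎

## 5. Proof of Theorem 1

We return to the data $H',s_u,Y_u,h_{uv}$ of Section 3, and extend each $h_{uv}$ by zero to $X\times X$.

For $u\in V(H')$, let $\Omega_u$ be the finite probability space whose outcome consists of a random model of $(u,s_u)$ and an independent padding. Each $\omega\in\Omega_u$ has a tag $c(\omega)$. Once $g$ is fixed, it also determines a lifted vertex $x(\omega)\in X$.

### Choosing the blow-up

There is $g\in\mathrm{GL}_{200}(\mathbb F)$ with the following two properties.

First, for every $u\in V(H')$ and $c\in\Lambda_u$,
$$\big|\mathbb P\big(x(\omega)\in Y_u\mid c(\omega)=c\big)-\mu(Y_u)\big|\le n^{-9}.\tag{10}$$

Second, for every arc $u\to v$ and every generic quadruple $\mathbf c$ of tags, independent $\omega_1,\omega_2\in\Omega_u$ and $\omega_3,\omega_4\in\Omega_v$ satisfy
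$$\left|\,\mathbb E\Big[\prod_{i=1}^2\prod_{j=3}^4h_{uv}\big(x(\omega_i),x(\omega_j)\big)\ \Big|\ \mathbf c\Big]-\mu(Y_u)^2\mu(Y_v)^2\,C_4(\nu_{s_u}h_{uv})\right|\le n^{-9},\tag{11}$$
where $C_4$ is computed on $Y_u\times Y_v$.

To see this, apply Lemma 7 to the models conditioned on their tags. For (10), Lemma 6(a) gives $\psi\equiv1$. For (11), Lemma 6(c) gives
$$\psi(y_1,y_2,y_3,y_4)=\prod_{i=1}^2\prod_{j=3}^4\nu_{s_u}(y_i,y_j).$$
By Markov's inequality, a random $g$ violates any one condition with probability $O(n^9q^{-2})=O(n^{-9})$. There are only $O(n)$ conditions, since $|K|=O(1)$. Fix a $g$ satisfying all of them.

### Dense regular pairs

Let $(\Omega_u^*,\pi_u)$ be $\Omega_u$ conditioned on the event $x(\omega)\in Y_u$. Recall that $\mu(Y_u)\ge n^{-2}$. By (10), this event has probability $(1+o(1))\mu(Y_u)$, both overall and conditional on any tag. In particular, each tag has $\pi_u$-probability $(1+o(1))/|\Lambda_u|$.

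For an arc $u\to v$, define $h^*_{uv}(\omega,\omega')=h_{uv}(x(\omega),x(\omega'))$ on $\Omega_u^*\times\Omega_v^*$. We estimate $C_4(h^*_{uv})$ by conditioning on the four tags. For generic tags, (10), (11) and Lemma 5 bound the conditional expectation by $\rho^4/4+o(1)$. The other quadruples have total probability at most $43/p+o(1)$, and $|h^*_{uv}|\le1$. Hence
$$C_4(h^*_{uv})\le\rho^4/4+43/p+o(1)\le\rho^4,$$
and so $\|h^*_{uv}\|_{\rm cut}\le\rho$.

For adjacent $u,v$, call $\omega\in\Omega_u^*$ and $\omega'\in\Omega_v^*$ *compatible* if the pair $(x(\omega),x(\omega'))$ has the chosen colour. By Lemma 5, the indicator of compatibility is at least $h^*_{uv}+\eta$. Suppose that $S\subseteq\Omega_u^*$ and $T\subseteq\Omega_v^*$ both have measure at least $\theta$. Since $\rho=\eta\theta^2/2$, the compatible pairs in $S\times T$ have measure at least
$$\eta\,\pi_u(S)\pi_v(T)-\rho\ \ge\ \frac\eta2\,\pi_u(S)\pi_v(T).\tag{12}$$

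### Conflicts are rare

For distinct $u,v\in V(H')$, say that $\omega\in\Omega_u$ and $\omega'\in\Omega_v$ *conflict* if either

- $x(\omega)=x(\omega')$, or
- $uv\notin E(H')$ and $x(\omega)x(\omega')\in E(\Gamma)$.

Equality forces the two padding vectors $b'$ to agree, which has probability $q^{-91}$. Lifting preserves brackets, so Lemma 6(b), applied in both directions, bounds the probability of the second event by $O(n^2/q)=O(n^{-7})$. Passing to $\Omega_u^*\times\Omega_v^*$ multiplies probabilities by at most $O(n^4)$. Conflicts therefore have $\pi_u\times\pi_v$-measure $O(n^{-3})$.

Call $\omega\in\Omega_u^*$ *safe* if
$$\sum_{v\ne u}\pi_v\{\omega':\omega'\text{ conflicts with }\omega\}\le n^{-3/2}.$$
The sum has expectation $O(n^{-2})$, so the unsafe elements have $\pi_u$-measure $o(1)$.

### The embedding

We choose safe elements $\omega_u\in\Omega_u^*$ one at a time, in any order. We ensure that no two conflict and that those chosen for adjacent vertices are compatible.

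For a vertex $v$ not yet treated, let $T_v\subseteq\Omega_v^*$ consist of the elements compatible with the choices at all treated neighbours of $v$. We maintain the bound $\pi_v(T_v)\ge(\eta/2)^j$, where $j$ is the number of these neighbours. In particular,
$$\pi_v(T_v)\ge(\eta/2)^\Delta=(\Delta+1)\theta.$$

Let $u$ be the next vertex. For each untreated neighbour $v$, discard the elements of $T_u$ that are compatible with less than an $\eta/2$ proportion of $T_v$, measured by $\pi_v$. By (12), this discards measure less than $\theta$ for each such $v$. Next discard the unsafe elements, which have measure $o(1)$. Finally, discard the elements that conflict with an earlier choice. Since the earlier choices are safe, these have measure at most $n\cdot n^{-3/2}=o(1)$.

A set of measure at least $\theta-o(1)>0$ remains. Any $\omega_u$ in it maintains all the requirements, so the process completes.

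Consider the map $u\mapsto x(\omega_u)$. Since there are no conflicts, it is injective and sends non-edges of $H'$ to non-edges of $\Gamma$. For every arc $u\to v$, Lemma 6(c) gives $[x(\omega_u),x(\omega_v)]\in L_{s_u}$, so $x(\omega_u)x(\omega_v)$ is an edge of $\Gamma$. By compatibility, this edge has the chosen colour. We have found a monochromatic induced copy of $H$.

Since $|V(\Gamma)|=q^{600}\le|K|^{600}n^{5400}$, Theorem 1 follows. ∎

## 6. Concluding remarks

Applying Theorem 1 to a disjoint union gives the same exponent for the off-diagonal induced Ramsey number of two bounded-degree graphs. Induced size-Ramsey numbers of bounded-degree graphs are also polynomial with an absolute exponent, since $\Gamma$ has at most $|V(\Gamma)|^2$ edges.

Two questions remain open. Our proof does not cover three or more colours, because Case 1 of Proposition 4 uses the fact that blue is almost complete wherever red is sparse. We also do not know the least admissible exponent in Theorem 1, and in particular whether it is $1$.
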